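\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Batchelor scale for steady flows]{Semiclassical analysis of the advection-diffusion operator and the Batchelor scale for steady flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, by a semiclassical trace formula, that no steady incompressible $C^2$ flow makes the decay rate of a passive scalar tend to infinity as the diffusivity tends to zero. The rate stays bounded for all small diffusivities if the flow has a closed streamline, and outside a thin set of diffusivities for an arbitrary flow.
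\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the non selfadjoint operators
\begin{equation}
P_\kappa=-\kappa\Delta+u\cdot\nabla ,\qquad 0<\kappa\le 1,
\end{equation}
where $u$ is a divergence free $C^2$ vector field on a closed connected Riemannian manifold $M$ of dimension $d$, for instance a flat torus. A passive scalar stirred by $u$ solves
\begin{equation}\label{ad}
\partial_t\theta+P_\kappa\theta=0 .
\end{equation}
The space $L^2_0$ of functions of mean zero is invariant, and the decay rate on it is
\begin{equation}
\gamma(\kappa)=\inf\{\Re\lambda:\ \lambda\text{ is an eigenvalue of }P_\kappa\text{ on }L^2_0\}.
\end{equation}

Batchelor \cite{Ba} predicted that stirring cannot drive the scalar to length scales smaller than a multiple of $\sqrt\kappa$. In terms of decay, this is the statement
\begin{equation}\label{conj}
\gamma(\kappa)=\mathcal O(1)\qquad(\kappa\to0).
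\end{equation}
For regular velocity fields, steady or not, it is known as the Batchelor scale conjecture; see Miles--Doering \cite{MD} and Hairer--Punshon-Smith--Rosati--Yoo \cite{HPRY}. The general lower bound on $\|\theta(t)\|$ is only doubly exponential in $t$ \cite{Po,MD}, and for time dependent fields particular solutions can indeed decay faster than any exponential \cite{Ro}. The known upper bounds on the rate of enhanced dissipation \cite{Se} concern estimates $\|e^{-tP_\kappa}\|_{L^2_0}\le Ce^{-at}$ with a controlled constant $C$, so they do not bound $\gamma(\kappa)$. For fields given by the stochastic Navier--Stokes equations, \cite{HPRY} bounds the rate by a negative power of $\kappa$. A uniform bound is obtained in \cite{CC} for a particular model which is white in time.

For steady fields, \eqref{conj} asks for the existence of an eigenvalue in a fixed strip. To our knowledge it was available only in two opposite situations: when $u\cdot\nabla$ has a non constant eigenfunction in $H^1$ \cite{FHPS}, and under uniform hyperbolicity, by combining \cite{DZ} and \cite{JZ} for Anosov flows. We make no global assumption on the dynamics. Let $\phi_t$ be the flow of $u$, and let
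\[
\Lambda=\lim_{t\to+\infty}\frac1t\log\max\big(\|d\phi_t\|_\infty,\|d\phi_{-t}\|_\infty\big)\le\|\nabla u\|_\infty
\]
be its stretching rate. A \emph{closed streamline} is a non constant periodic orbit. A zero of $u$ is \emph{hyperbolic} if $\nabla u$ has no eigenvalue on the imaginary axis there.

\begin{theorem}\label{main}
Let $C_d=(2d+1)(4d+6)$. For every divergence free $C^2$ field $u$,
\[
\liminf_{\kappa\to0}\gamma(\kappa)\le C_d\Lambda .
\]
More precisely:
\begin{enumerate}
\item[(a)] If $u$ has a closed streamline or a non hyperbolic zero, then $\limsup_{\kappa\to0}\gamma(\kappa)\le C_d\Lambda$.
\item[(b)] Let $u$ be arbitrary, $\Gamma>\Lambda$, and $E=\{\kappa:\gamma(\kappa)>C_d\Gamma\}$. There exist $\beta,\kappa_0>0$ such that
\[
\kappa_1\in E,\ \kappa_1\le\kappa_0\quad\Longrightarrow\quad E\cap[\kappa_1^2,\ \kappa_1-\kappa_1^{1+\beta}]=\emptyset .
\]
In particular $E\cap(0,\kappa]$ has measure at most $\kappa^2+\kappa^{1+\beta}$ for $\kappa\le\kappa_0$.
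\item[(c)] For arbitrary $u$, $\gamma(\kappa)=o(|\log\kappa|)$ as $\kappa\to0$.
\end{enumerate}
\end{theorem}

The consequence for the filamentation length $\ell(t)=\|\theta(t)\|_{\dot H^{-1}}/\|\theta(t)\|_{L^2}$ used in \cite{MD} is the following.

\begin{corollary}\label{scale}
Let $\Gamma>\Lambda$ and $\kappa\notin E$. For all real data $\theta(0)\in L^2_0$ outside a proper closed subspace, the solution of \eqref{ad} satisfies $\|\theta(t)\|_{L^2}\ge ce^{-C_d\Gamma t}$ for some $c>0$, and
\[
\liminf_{T\to\infty}\frac1T\int_0^T\ell(t)\,dt\ \ge\ \sqrt{\frac{\kappa}{C_d\Gamma}}\;.
\]
\end{corollary}

Some data must be excluded, since eigenfunctions with large $\Re\lambda$ decay quickly.

\begin{remark}
The order of magnitude in Theorem \ref{main} is optimal, and case (a) contains all nowhere vanishing flows of positive entropy in dimension three (see Section \ref{S5}). Two questions are not settled here. We do not know whether $E$ can accumulate at $0$ for a flow outside case (a). We also do not treat general time dependent fields; Section \ref{S5} gives a partial result for periodic ones.
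\end{remark}

The method is that of Helffer--Robert--Wang \cite{HRW}. Chanillo--Helffer--Laptev \cite{CHL} had found eigenvalues of operator pencils by applying Lidskii's theorem to the powers of a compact operator. In \cite{HRW} the traces of these powers are shown to be non zero by evaluating them in a semiclassical limit. We apply this scheme to $e^{-P_\kappa}$, with semiclassical parameter $h=\sqrt\kappa$. Because of the constant eigenfunction, the quantity which must not vanish is
\begin{equation}\label{qty}
\Tr e^{-tP_\kappa}-1 .
\end{equation}
A fixed power $t$ gives only $\gamma(\kappa)=\mathcal O(|\log h|)$, so we let $t$ grow like $|\log h|$ (Section \ref{S2}). In Section \ref{S3} we replace the trace, at such times, by a positive classical integral, with a small \emph{relative} error. This integral is studied in Section \ref{S4}. For a steady flow, a point which returns close to itself does so together with an arc of its streamline, and this arc contributes about $h^{-1}$ to the trace. The trace can then be close to $1$ only for very special values of $h$.

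Gaussian approximations of small noise kernels over logarithmic times go back to Kifer \cite{Ki}, and weak noise trace formulas for isolated orbits appear in Gaspard \cite{Ga}. The idea of combining positivity with the iterates of one closed orbit is used by Jin--Zworski \cite{JZ} for resonances.

\section{The approach by Lidskii's theorem}\label{S2}

From now on $\kappa=h^2$ and $P=P_\kappa$, with domain $H^2(M)$. Let $p_t(x,\cdot)$ be the solution of \eqref{ad} with initial value $\delta_x$. This kernel is continuous and non negative for $t>0$. Since $u$ is divergence free, it has integral $1$ in each variable, and
\begin{equation}\label{energy}
\tfrac12\tfrac{d}{dt}\|\theta\|_{L^2}^2=-\kappa\|\nabla\theta\|_{L^2}^2 .
\end{equation}
The drift does not appear in \eqref{energy}. Nash's argument \cite{Na} therefore gives $p_t\le C(1+(\kappa t)^{-d/2})$ with $C=C(M)$, so that
\begin{equation}\label{nash}
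0\le p_t(x,y)\le Ch^{-d},\qquad t\ge1/2 .
\end{equation}
Hence the square of the Hilbert--Schmidt norm of $e^{-P/2}$ is at most $Ch^{-d}$. For $t\ge1$ the operator $e^{-tP}$ is then of trace class, and
\[
Z_h(t):=\Tr e^{-tP}=\iint p_{t/2}(x,y)p_{t/2}(y,x)\,dx\,dy=\int_Mp_t(x,x)\,dx .
\]

We use two classical facts (see \cite{Si}).

\begin{theorem}[Lidskii, Weyl]
If $\mathcal C$ is of trace class, its non zero eigenvalues $\mu_j$, counted with algebraic multiplicity, satisfy $\sum\mu_j=\Tr\mathcal C$ and $\sum|\mu_j|\le\|\mathcal C\|_{\rm tr}$.
\end{theorem}

Let $\lambda_j$ be the eigenvalues of $P$ on $L^2_0$, with algebraic multiplicity. They have positive real parts by \eqref{energy}. The semigroup is compact, so its non zero eigenvalues are $1$ and the $e^{-t\lambda_j}$. Thus
\begin{equation}\label{weyl}
Z_h(t)-1=\sum_je^{-t\lambda_j},\qquad \sum_je^{-\Re\lambda_j}\le Ch^{-d}.
\end{equation}
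Let $N_\kappa(A)$ be the number of $j$ with $\Re\lambda_j<A$. Splitting the first sum at $\Re\lambda_j=A$ gives

\begin{lemma}\label{lid}
There is $C=C(M)$ such that, for all $A\ge0$ and $t\ge1$,
\[
|Z_h(t)-1|\le N_\kappa(A)+Ch^{-d}e^{-A(t-1)} .
\]
\end{lemma}

\begin{proof}[Proof of Corollary \ref{scale}]
By \eqref{weyl}, the finite infimum $\gamma=\gamma(\kappa)\le C_d\Gamma$ is attained at an eigenvalue $\lambda$. Take $\psi\in L^2_0$ of norm $1$ with $P^*\psi=\bar\lambda\psi$, and assume $\langle\theta(0),\psi\rangle\ne0$. Then
\[
\|\theta(t)\|_{L^2}\ge|\langle\theta(t),\psi\rangle|=e^{-\gamma t}|\langle\theta(0),\psi\rangle| .
\]
By interpolation, $\ell^{-2}\le\|\nabla\theta\|_{L^2}^2/\|\theta\|_{L^2}^2$. So \eqref{energy} yields
\[
\kappa\int_0^T\ell^{-2}\,dt\le\log\frac{\|\theta(0)\|_{L^2}}{\|\theta(T)\|_{L^2}}\le\gamma T+\mathcal O(1).
\]
Jensen's inequality gives $\frac1T\int_0^T\ell\ge(\frac1T\int_0^T\ell^{-2})^{-1/2}$, which ends the proof.
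\end{proof}

\section{The semiclassical criterion}\label{S3}

Fix $\Gamma>\Lambda$; note that $\Gamma>0$. The constants $c,C>0$ may depend on $M,u,\Gamma$, but not on $h$, $t$ or the points of $M$. We write $f\asymp g$ for $cg\le f\le Cg$, and we set
\[
m=e^{\Gamma t},\qquad L=\log(1/h).
\]
For all real $s$,
\begin{equation}\label{flow}
\|d\phi_s\|_\infty\le Ce^{\Gamma|s|},\qquad \|\nabla d\phi_s\|_\infty\le Ce^{2\Gamma|s|}.
\end{equation}
The first bound follows from the definition of $\Lambda$. For the second, write $\phi_s$ as a composition of maps of time at most one. The chain rule bounds $\nabla d\phi_s$ by $C\sum_{0\le j\le|s|}e^{\Gamma(|s|-j)}e^{2\Gamma j}$.

We introduce the positive endomorphism of $T_{\phi_s(x)}M$
\begin{equation}\label{Sig}
\Sigma_s(x)=\int_0^s d\phi_{s-s'}(\phi_{s'}(x))\;d\phi_{s-s'}(\phi_{s'}(x))^*\,ds' .
\end{equation}
Applying \eqref{flow} to $d\phi_{s-s'}$ and to its inverse, we get
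\begin{equation}\label{Sigb}
c\min(s,1)\le\Sigma_s(x)\le C\min(s,1)\,m^2,\qquad 0<s\le t .
\end{equation}
Let $r_0>0$ be smaller than the injectivity radius of $M$, and put
\[
R_t=\{x\in M:\ \dist(\phi_t(x),x)\le r_0/2\}.
\]
For $x\in R_t$ we define
\[
y_t(x)=\exp_{\phi_t(x)}^{-1}(x),\qquad S_t(x)=\tfrac14\big\langle\Sigma_t(x)^{-1}y_t(x),y_t(x)\big\rangle .
\]
The classical integral is
\begin{equation}\label{G}
G_h(t)=(4\pi h^2)^{-d/2}\int_{R_t}\big(\det\Sigma_t(x)\big)^{-1/2}e^{-S_t(x)/h^2}\,dx .
\end{equation}

\begin{theorem}\label{trace}
As $h\to0$, uniformly in $t\ge1$ such that $h\le m^{-5}$,
\[
Z_h(t)=\big(1+\mathcal O(h^{1/2})\big)\,G_h(t)+\mathcal O(h^\infty).
\]
\end{theorem}

\begin{proof}
We fix $x\in M$ and approximate $p_s(x,\cdot)$ for $0<s\le t$.

\emph{Moving coordinates.} Let $e_s:\mathbb R^d\to T_{\phi_s(x)}M$ be an orthonormal frame which is parallel along the orbit of $x$. Put $\Psi_s(y)=\exp_{\phi_s(x)}(e_sy)$ for $|y|<r_0$. In these coordinates
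\[
\partial_s+P=\partial_s+b(s,y)\cdot\nabla_y-h^2\Big(\sum a^{ij}(s,y)\partial_i\partial_j+\sum a^i(s,y)\partial_i\Big),
\]
where $b=(d\Psi_s)^{-1}(u\circ\Psi_s-\partial_s\Psi_s)$. If $B_s$ is the matrix of $\nabla u(\phi_s(x))$ in the frame $e_s$, then
\begin{equation}\label{coef}
b=B_sy+\mathcal O(|y|^2),\qquad a^{ij}=\delta^{ij}+\mathcal O(|y|^2),\qquad a^i=\mathcal O(|y|).
\end{equation}
The last two relations hold in any normal coordinates. For the first, note that $\partial_s\Psi_s(y)$ is the value at time $1$ of the Jacobi field along the radial geodesic with initial value $u(\phi_s(x))$ and zero initial derivative. It thus equals the parallel transport of $u(\phi_s(x))$ up to $\mathcal O(|y|^2)$, and Taylor's formula for $u$ gives the claim.

\emph{The Gaussian.} In the frame $e_s$ we have $\dot\Sigma_s=B_s\Sigma_s+\Sigma_sB_s^T+I$, and $B_s$ has trace zero. Therefore
\[
F(s,y)=(4\pi h^2)^{-d/2}(\det\Sigma_s)^{-1/2}e^{-Q},\qquad Q=\frac{\langle\Sigma_s^{-1}y,y\rangle}{4h^2},
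\]
solves $\partial_sF+B_sy\cdot\nabla F=h^2\sum\partial_i^2F$ and tends to $\delta_0$ as $s\to0$. With $\tau=\min(s,1)$, \eqref{Sigb} gives
\begin{equation}\label{Fb}
|y|^2\le Ch^2\tau m^2Q,\qquad|\nabla F|\le\frac{CQ^{1/2}}{h\tau^{1/2}}F,\qquad|\nabla^2F|\le\frac{C(1+Q)}{h^2\tau}F .
\end{equation}
Let $0\le\chi\le1$ be smooth, supported in $\{|y|<r_0\}$, and equal to $1$ for $|y|\le r_0/2$. We regard $w=\chi F$ as a function on $(0,t]\times M$. Using \eqref{coef}, and $|y|\ge r_0/2$ on the support of $\nabla\chi$, we find
\begin{align*}
|(\partial_s+P)w|&\le C\big(|y|^2F+(|y|^2+h^2|y|)|\nabla F|+h^2|y|^2|\nabla^2F|\big)\\
&\le Chm^2(1+Q)^2F .
\end{align*}
Where $Q\le L^2$ we have $|y|\le ChmL$, so $\chi=1$ there for small $h$. Consequently
\begin{equation}\label{res}
|(\partial_s+P)w|\le\eta w+r,\qquad \eta=Chm^2L^4,
\end{equation}
where $r=C(1+Q)^2F$ on $\{Q>L^2,\ |y|<r_0\}$ and $r=0$ elsewhere. We have $\|r(s)\|_{L^1}\le Ce^{-L^2/2}$ for all $s$, and $\|r(s)\|_{L^\infty}\le Ch^{-d}e^{-L^2/2}$ for $s\ge1/2$. Since $m\le h^{-1/5}$ and $t\le CL$, we also have $\eta t\le h^{1/2}$ for small $h$.

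\emph{Comparison.} By \eqref{res},
\[
(\partial_s+P)(e^{\eta s}w)\ge-2r,\qquad(\partial_s+P)(e^{-\eta s}w)\le 2r .
\]
Apply Duhamel's formula on $[s_0,t]$, use the positivity of the semigroup, and let $s_0\to0$. As $w(s_0)\to\delta_x$, we obtain
\[
e^{-\eta t}w(t)-\rho\le p_t(x,\cdot)\le e^{\eta t}w(t)+\rho,\qquad\rho=2\int_0^te^{-(t-s)P}r(s)\,ds .
\]
We estimate the integrand by \eqref{nash} for $s\le1/2$ and by the maximum principle for $s\ge1/2$. This gives $\|\rho\|_{L^\infty}\le Cth^{-d}e^{-L^2/2}=\mathcal O(h^\infty)$.

Finally we evaluate at the point $x$ and integrate in $x$. If $x\in R_t$, then $w(t,x)$ is the integrand of \eqref{G}, prefactor included. Otherwise $w(t,x)=0$ or $Q>L^2$, and $w(t,x)=\mathcal O(h^\infty)$.
\end{proof}

Theorem \ref{trace} implies $|G_h-1|\le2|Z_h-1|+Ch^{1/2}$. Together with Lemma \ref{lid}, this gives

\begin{corollary}[The semiclassical criterion]\label{crit}
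For $h$ small, $t\ge1$, $h\le m^{-5}$ and every finite $A$ with $0\le A\le\gamma(h^2)$,
\begin{equation}\label{criteq}
|G_h(t)-1|\le C\big(h^{1/2}+h^{-d}e^{-A(t-1)}\big),
\end{equation}
with $C$ independent of $A$. In particular, for such $h$ and $t>1$,
\begin{equation}\label{crit2}
|G_h(t)-1|\ge\tfrac13\quad\Longrightarrow\quad\gamma(h^2)\le\frac{dL+C}{t-1}.
\end{equation}
\end{corollary}

\section{An application of the criterion: steady flows}\label{S4}

In this section $t\ge t_0$, where $t_0$ is large and depends only on $M,u,\Gamma$. We first freeze the covariance near a returning point.

\begin{lemma}\label{local}
Suppose that $\dist(\phi_t(x_0),x_0)\le m^{-4}$. In normal coordinates $z$ centered at $x_0$, let $v(z)=z-\phi_t(z)$, and let $\Sigma$ be the matrix of $\Sigma_t(x_0)$, viewed as a contravariant tensor. Then $c\le\Sigma\le Cm^2$, the ball $\{|z|\le m^{-4}\}$ lies in $R_t$, and on this ball
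\begin{gather}
|dv|\le Cm,\qquad|d^2v|\le Cm^2,\label{dv}\\
S_t(z)\asymp|\Sigma^{-1/2}v(z)|^2,\qquad\det\Sigma_t(z)\asymp\det\Sigma .\label{frozen}
\end{gather}
\end{lemma}

\begin{proof}
On the ball, $|\phi_t(z)|\le Cm^{-3}$ by \eqref{flow}. So $\phi_t(z)$ lies in the chart and $z\in R_t$. The bounds \eqref{dv} follow from \eqref{flow}, and those on $\Sigma$ from \eqref{Sigb}.

By \eqref{Sig} and \eqref{flow}, the covariant derivative of $\Sigma_t$ with respect to $x$ is bounded by $C\int_0^te^{3\Gamma(t-s)}e^{\Gamma s}ds\le Cm^3$. The coordinate derivative differs from it by $\mathcal O(\|d\phi_t\|\,\|\Sigma_t\|)=\mathcal O(m^3)$. Hence $\Sigma_t(z)=\Sigma+\mathcal O(m^{-1})$, and so $\Sigma/2\le\Sigma_t(z)\le2\Sigma$.

Moreover $y_t(z)=v+\mathcal O(|v|^2)$ with $|v|\le Cm^{-3}$. Thus
\[
|\Sigma^{-1/2}(y_t(z)-v)|\le Cm^{-3}|v|\le Cm^{-2}|\Sigma^{-1/2}v| ,
\]
and \eqref{frozen} follows.
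\end{proof}

The next lemma is the main point.

\begin{lemma}\label{tube}
Let $h\le m^{-6}$.
\begin{enumerate}
\item[(i)] If $x_0\in R_t$ and $S_t(x_0)\le dh^2$, then $G_h(t)\ge c\,|u(x_0)|\,h^{-1}m^{-2d-3}$.
\item[(ii)] If $\phi_t(x_0)=x_0$ and $1$ is an eigenvalue of $d\phi_t(x_0)$, then $G_h(t)\ge c\,h^{-1/2}m^{-2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $S_t(x_0)\le dh^2$. So $\dist(\phi_t(x_0),x_0)\le Cmh\le m^{-4}$, Lemma \ref{local} applies, and $|\Sigma^{-1/2}v(0)|\le Ch$.

Suppose that $K\subset\{|z|\le m^{-4}/2\}$ is an arc of diameter $\delta$ on which $|v(z)-v(0)|\le Ch$. By \eqref{dv} a bound of the same form holds on the neighborhood of $K$ of radius $h/m$, whose volume is at least $c\delta(h/m)^{d-1}$. On this neighborhood \eqref{frozen} gives $S_t\le Ch^2$ and $(\det\Sigma_t)^{-1/2}\ge cm^{-d}$. The integrand of \eqref{G} is positive, so
\begin{equation}\label{arc}
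G_h(t)\ge c\,\delta\,h^{-1}m^{1-2d}.
\end{equation}

For (i) we take $K=\{\phi_s(0):0\le s\le s_1\}$, with $s_1=m^{-4}/(2+2\|u\|_\infty)$. Because $u$ is steady, $\phi_s$ and $\phi_t$ commute, and
\begin{equation}\label{comm}
v(\phi_s(0))=\phi_s(0)-\phi_s(\phi_t(0)).
\end{equation}
Gronwall's lemma gives $|v(\phi_s(0))-v(0)|\le Cs|v(0)|\le Cm^{-3}h$. It also gives $|u(\phi_s(0))-u(0)|\le Cs|u(0)|$, so that $\delta\ge s_1|u(x_0)|/2$. Now apply \eqref{arc}.

For (ii), let $\xi$ be a unit vector with $dv(0)\xi=0$, and take $K=\{s\xi:0\le s\le h^{1/2}/(2m)\}$. On $K$ we have $|v|\le Cm^2s^2\le Ch$ by \eqref{dv}, and \eqref{arc} applies again.
\end{proof}

We now prove Theorem \ref{main}. Put $k=4d+6$, so that $C_d=(2d+1)k$.

\medskip\noindent\textbf{The case of a closed streamline or of a non hyperbolic zero.}
In the first situation, let $x_0$ lie on the streamline and let $T_0$ be its period. In the second, let $x_0$ be the zero and choose $T_0>0$ such that $1$ is an eigenvalue of $d\phi_{T_0}(x_0)=e^{T_0\nabla u(x_0)}$. Given a small $h$, let $t$ be the largest multiple of $T_0$ with $h\le m^{-k}$. Then
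\[
t=\frac{L}{k\Gamma}+\mathcal O(1).
\]
Lemma \ref{tube} gives $G_h(t)\ge cm^3$ in both situations, and this tends to infinity as $h\to0$. By \eqref{crit2},
\[
\limsup_{\kappa\to0}\gamma(\kappa)\le dk\,\Gamma<C_d\Gamma .
\]
So (b) and (c) hold in this case. Letting $\Gamma$ decrease to $\Lambda$ proves (a).

\medskip\noindent\textbf{The remaining case.}
Now $u$ has no closed streamline and its zeros are hyperbolic, hence finite in number. Let $W_t$ be the union of the closed balls of radius $m^{-4}$ centered at the zeros; it may be empty. Since the zeros are non degenerate,
\begin{equation}\label{speed}
|u|\ge cm^{-4}\quad\text{outside }W_t .
\end{equation}
We write $G_h=G_h^0+G_h^1$ for the contributions of $W_t$ and of $R_t\setminus W_t$ to \eqref{G}.

\begin{lemma}\label{zeros}
There is $\sigma>0$ such that $G_h^0(t)\le Ce^{-\sigma t}$ for all $h$ and all $t\ge t_0$.
\end{lemma}

\begin{proof}
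Let $x_0$ be a zero, $B=\nabla u(x_0)$ and $D=I-e^{tB}$. The matrix $B$ is hyperbolic and has trace zero, so it has an eigenvalue with positive real part. Separating its stable and unstable subspaces, we get $\|D^{-1}\|\le C$ and $|\det D|\ge ce^{\sigma t}$ for some $\sigma>0$.

For $|z|\le m^{-4}$, \eqref{dv} gives $v(z)=Dz+\mathcal O(m^{-2}|z|)$, while $|\Sigma^{-1/2}Dz|\ge cm^{-1}|z|$. Hence $S_t(z)\ge c|\Sigma^{-1/2}Dz|^2$ by \eqref{frozen}. The contribution of this ball is therefore at most
\[
Ch^{-d}(\det\Sigma)^{-1/2}\int_{\mathbb R^d}e^{-c|\Sigma^{-1/2}Dz|^2/h^2}dz\le\frac{C}{|\det D|}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (b)]
Let $\kappa_1=h_1^2\in E$ be small, and define $t$ by $h_1=m^{-k}$. Consider any $h\in[h_1^2,h_1]$ with $h^2\in E$; the value $h=h_1$ is allowed. We apply \eqref{criteq} at this same time $t$, with $A=C_d\Gamma$. Since
\[
h^{-d}e^{-At}\le h_1^{-2d}\,h_1^{2d+1}=h_1,
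\]
we obtain $|G_h(t)-1|\le Ch_1^{1/2}$. Also $e^{-\sigma t}$ is a fixed positive power of $h_1$. By Lemma \ref{zeros}, there is thus $\alpha>0$ such that, for $h_1$ small enough,
\begin{equation}\label{near1}
|G^1_h(t)-1|\le h_1^{\alpha}\qquad\text{if } h\in[h_1^2,h_1],\ h^2\in E .
\end{equation}

We claim that
\begin{equation}\label{gap}
S_t>dh_1^2\quad\text{on }R_t\setminus W_t .
\end{equation}
Otherwise Lemma \ref{tube}(i) and \eqref{speed} would give $G_{h_1}(t)\ge cm^{k-2d-7}\ge cm$. For small $h_1$ this contradicts $|G_{h_1}(t)-1|\le Ch_1^{1/2}$.

By \eqref{gap}, for $x\in R_t\setminus W_t$ and $h\le h_1$,
\[
h\frac{\partial}{\partial h}\log\big(h^{-d}e^{-S_t(x)/h^2}\big)=\frac{2S_t(x)}{h^2}-d\ge d\ge1 .
\]
The sets $R_t,W_t$ and the functions $S_t,\Sigma_t$ do not depend on $h$. Hence
\[
G^1_h(t)\le\frac h{h_1}\,G^1_{h_1}(t),\qquad h\le h_1 .
\]
Now let $\kappa=h^2\in E\cap[\kappa_1^2,\kappa_1]$. Using \eqref{near1} at $h$ and at $h_1$, we get
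\[
\frac{\kappa}{\kappa_1}\ge\Big(\frac{1-h_1^\alpha}{1+h_1^\alpha}\Big)^2\ge1-4\kappa_1^{\alpha/2}>1-\kappa_1^{\beta},
\]
with $\beta=\alpha/4$ and $\kappa_1$ small. This is the implication in (b).

For the bound on the measure, let $\kappa\le\kappa_0$ and let $\kappa_1\in E$ tend to $\kappa_*=\sup(E\cap(0,\kappa])$. We find that $E\cap(0,\kappa]$ is contained in $(0,\kappa_*^2]\cup[\kappa_*-\kappa_*^{1+\beta},\kappa_*]$.
\end{proof}

The first assertion of Theorem \ref{main} follows from (b), since $\Gamma>\Lambda$ is arbitrary.

\begin{proof}[Proof of (c)]
Fix $t$ so large that $G^0_h(t)\le1/2$ for all $h$. There is no closed streamline, so $\phi_t$ has no fixed point in the compact closure of $R_t\setminus W_t$. Thus $S_t$ has a positive lower bound there, and $G_h^1(t)\to0$ as $h\to0$. By \eqref{crit2},
\[
\limsup_{h\to0}\frac{\gamma(h^2)}{L}\le\frac d{t-1}.
\]
It remains to let $t\to\infty$.
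\end{proof}

\medskip\noindent\textbf{The number of slow modes.}
One closed streamline produces many eigenvalues in a fixed strip.

\begin{proposition}\label{count}
Suppose that $u$ has a closed streamline. For every $\delta\in(0,1/2)$ there is $A>0$ such that $N_\kappa(A)\ge\kappa^{-1/2+\delta}$ for all small $\kappa$.
\end{proposition}

\begin{proof}
Choose $0<\varepsilon\le1/6$ with $(2d+3)\varepsilon<2\delta$. Let $t$ be the largest multiple of the period with $m\le h^{-\varepsilon}$. Theorem \ref{trace} and Lemma \ref{tube}(i) give $Z_h(t)\ge ch^{-1+(2d+3)\varepsilon}$. For $A=d\Gamma/\varepsilon$ we have $h^{-d}e^{-A(t-1)}=\mathcal O(1)$, and Lemma \ref{lid} gives the result.
\end{proof}

\section{Comparison with earlier results}\label{S5}

\subsection{Steady flows}
The spectral gap of $-\Delta+a\,u\cdot\nabla$ equals $a\,\gamma(1/a)$. Franke--Hwang--Pai--Sheu \cite{FHPS} determined its limit as $a\to\infty$. It is infinite exactly when $u\cdot\nabla$ has no non constant eigenfunction in $H^1$, that is, for the relaxation enhancing flows of \cite{CKRZ}. Theorem \ref{main} limits the speed of this divergence: the gap divided by $a$ never tends to infinity.

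For Anosov flows, Dyatlov--Zworski \cite{DZ} showed that the eigenvalues of $P_\kappa$ converge to the Pollicott--Ruelle resonances, and Jin--Zworski \cite{JZ} found infinitely many resonances in a strip. Proposition \ref{count} is a counterpart of the latter result at positive diffusivity, for flows which need not have a resonance theory. For contact Anosov flows, Tao--Zworski \cite{TZ} proved that $\|e^{-tP_\kappa}\|_{L_0^2}\le C\kappa^{-K}e^{-ct}$. Then $\gamma(\kappa)\ge c$, so the bound in Theorem \ref{main} cannot in general be replaced by $o(1)$.

In dimension three, a nowhere vanishing $C^2$ field of positive topological entropy has closed streamlines (see \cite{LS}). For all these chaotic flows, \eqref{conj} holds with no exceptional set.

\subsection{Time periodic flows}
Let $u(t,x)$ be $C^2$, divergence free and $1$-periodic in $t$. Let $\phi_{t,s}$ be its flow from time $s$ to time $t$, and $f=\phi_{1,0}$. We define $\Lambda$ by means of the iterates $f^{\pm n}$, and $e^{-\gamma(\kappa)}$ as the spectral radius on $L^2_0$ of the solution operator of \eqref{ad} over one period.

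Replace $\phi_s$ by $\phi_{s,0}$ and $d\phi_{s-s'}$ by $d\phi_{s,s'}$, and take $t$ to be an integer. The proofs of Corollary \ref{crit}, Lemma \ref{local} and Lemma \ref{tube}(ii) then go through unchanged. Only \eqref{comm}, and with it Lemma \ref{tube}(i), is lost.

\begin{proposition}
Suppose that $f^q(x_0)=x_0$, and let $J=df^q(x_0)$. Assume that some eigenvalue of $J$ is a root of unity, or that $\sup_{j\in\mathbb Z}\|J^j\|<\infty$. Then $\limsup_{\kappa\to0}\gamma(\kappa)\le C_d\Lambda$. On a surface, this applies as soon as $f$ has one non hyperbolic periodic point.
\end{proposition}

\begin{proof}
As in the proof of Theorem \ref{main}(a), it is enough to find a set of integers $t$, with bounded gaps, such that $G_h(t)\ge2$ when $t$ is large and $h\le m^{-k}$. If an eigenvalue of $J$ is a root of unity, Lemma \ref{tube}(ii) provides it.

In the other case, the closure of $\{J^j\}$ is a compact group. So, for $\varepsilon>0$, the integers $t=jq$ with $\|J^j-I\|\le\varepsilon$ have bounded gaps. Along the orbit of $x_0$ the maps $d\phi_{t,s}$ and their inverses are bounded, whence $\Sigma\asymp tI$ in Lemma \ref{local}. For large $t$, \eqref{dv} gives $|v(z)|\le2\varepsilon|z|$ when $|z|\le m^{-4}$. Thus $S_t\le Ch^2$ on the smaller ball $|z|\le h\sqrt t/\varepsilon$, and
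\[
G_h(t)\ge ch^{-d}t^{-d/2}(h\sqrt t/\varepsilon)^d=c\,\varepsilon^{-d},
\]
with $c$ independent of $\varepsilon$. We choose $\varepsilon$ so that $c\varepsilon^{-d}\ge2$.

On a surface $|\det J|=1$. If $J$ is not hyperbolic, its eigenvalues are $\pm1$ or form a non real conjugate pair on the unit circle, so one of the two assumptions holds.
\end{proof}

Bounds on the stretching alone cannot give the general periodic case. To see this, let $f$ be a hyperbolic automorphism of $\mathbb T^2$ and consider the pulsed model $U\theta=e^{\kappa\Delta}(\theta\circ f^{-1})$. No non zero frequency is periodic, so $\Tr U^n=1$ for every $n\ge1$, and $U$ has no non zero eigenvalue on $L^2_0$. Here the analogue of \eqref{qty} vanishes identically. This $f$ is not the period map of a flow, and a proof of \eqref{conj} for all periodic flows would have to use that difference.

\end{document}
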